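# Finitely many periodic points force holomorphic spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Chance–McDuff conjecture in its geometric form for all closed symplectic manifolds, and in its Gromov–Witten form for all semipositive ones. If $M$ admits a Hamiltonian diffeomorphism with finitely many periodic points, then every compatible almost complex structure has a non-constant holomorphic sphere. If $M$ is also semipositive, then $c_1(M)$ is not nilpotent in rational quantum cohomology. It follows that the Conley conjecture holds for $M^{2n}$ whenever the minimal Chern number is at least $n+2$, which proves a conjecture of Gürel with the optimal bound. The main tool is a connection on the filtered $\mathbb Z/p$-equivariant Floer complex of an iterate.

## 1. Introduction

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold with $n\ge1$ and minimal Chern number $N$. The *Conley conjecture holds for $M$* if every Hamiltonian diffeomorphism of $M$ has infinitely many periodic points. It fails for $\mathbb{CP}^n$, and the basic problem is to understand when it can fail.

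Chance and McDuff conjectured that failure forces a non-zero Gromov–Witten invariant, or at least a non-constant holomorphic sphere. Gürel conjectured that failure is impossible when $N$ is large, for instance when $N>2n$. See [GG4] and [BSWX, §1.1]. The algebraic hypotheses of the action–index relations of Chance, Ginzburg and Gürel [CGG] reflect the same expectation.

### Results

**Theorem A.** *Let $M$ be any closed symplectic manifold admitting a Hamiltonian diffeomorphism with finitely many periodic points. Then for every $\omega$-compatible almost complex structure $J$ there is a non-constant $J$-holomorphic sphere in $M$.*

Recall that $M$ is *semipositive* if no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\le c_1(A)<0$. This holds if $M$ is monotone, if $\dim M\le6$, or if $N\ge n-2$. We write $*$ for the small quantum product, in which a class $A$ has weight $T^{\omega(A)}q^{c_1(A)}$.

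**Theorem B.** *Let $M$ be a closed semipositive symplectic manifold admitting a Hamiltonian diffeomorphism with finitely many periodic points. Then $c_1(M)$ is not nilpotent in $QH^*(M;\mathbb Q)$. In particular, some genus zero invariant $\langle c_1,a,b\rangle_A$ with $1\le c_1(A)\le n+1$ is non-zero.*

Neither theorem assumes non-degeneracy or any bound on the number of periodic points.

The last sentence of Theorem B follows from the non-nilpotence and this standard fact about semipositive manifolds:

$$\text{a class }A\neq0\text{ contributes to the operator }c_1*\text{ only if }1\le c_1(A)\le n+1.\tag{1}$$

Negative values of $c_1(A)$ are excluded by semipositivity, zero by the divisor axiom, and values above $n+1$ by degree. Since manifolds with $N\ge n+2$ are semipositive, we obtain Gürel's conjecture.

**Corollary C.** *The Conley conjecture holds for every closed symplectic manifold with $N\ge n+2$.*

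This is sharp, since $\mathbb{CP}^n$ has $N=n+1$. The theorems also give the Conley conjecture, for every Kähler form, on compact Kähler manifolds without rational curves and on projective surfaces and threefolds with nef canonical class.

Theorem 1.1(ii) of [CGG] assumes a class $a$ of positive degree with $a^{*d}\ne0$ for large $d$. It produces $\lfloor 2N/|a|\rfloor$ fixed points with equal augmented action. By Theorem B one can always take $a=c_1$.

**Corollary D.** *On any closed monotone symplectic manifold, a non-degenerate Hamiltonian diffeomorphism with finitely many periodic points has $N$ distinct fixed points with the same augmented action.*

### Previous results

After the work of Salamon–Zehnder [SaZ], Hingston [Hi] and Ginzburg [Gi], the Conley conjecture was proved when $c_1|_{\pi_2}=0$ [GG1, He] and for negative monotone manifolds [GG3, CGG]. The most general result of this kind is [GG5]: the conjecture holds unless some $A\in\pi_2(M)$ has $\omega(A)>0$ and $c_1(A)>0$. These results do not apply when $\omega$ and $c_1$ are linearly independent on $\pi_2(M)$.

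Holomorphic spheres had been obtained from *pseudo-rotations*, whose iterates have the homologically minimal number of fixed points. This is due to Çineli–Ginzburg–Gürel [ÇGG1, ÇGG2] and Shelukhin [Sh1], and for all closed $M$ to Bai–Shelukhin–Wilkins–Xu [BSWX]. The last paper also treats maps whose own fixed point count is homologically minimal over $\mathbb Q$. Rezchikov [Re] related such results to rational Gromov–Witten invariants. Theorems A and B remove the minimality hypothesis.

Two things are not proved here. Under minimality, [BSWX] obtain a sphere through every point, and we do not. We also do not prove Theorem B without semipositivity, which would require carrying out Section 5 in a virtual framework such as [BX].

### Method

Suppose that $\varphi$ has finitely many periodic points and $c_1$ is nilpotent. Fix a large prime $p$ and let $k\to\infty$. The $\mathbb Z/p$-equivariant Floer complex of $\varphi^{kp}$ has a model of bounded rank, whose differential vanishes up to energy proportional to $k$.

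We construct a connection on this complex. Its zero-energy part is diagonal and records the Conley–Zehnder indices modulo $p$. Equivariant $p$-th powers satisfy the quantum differential equation of the unit, so in the limit the connection has a regular singularity. The power of the unit itself then forces one index to be extremal. The corresponding orbit is a symplectically degenerate maximum, and this gives infinitely many periodic points.

The connection is a filtered, finite-group analogue of the one in [Se2]. Its compatibility with the product adapts an argument of Seidel–Wilkins [SW]. The growth of the shortest bar is an idea from [Sh2, ÇGG3]. Besides standard Floer theory, we use the properties of quantum Steenrod operations listed in Section 3 and the results (F1)–(F4) below.

**Notation.** From now on $p$ is an odd prime and $G=\mathbb Z/p$ has generator $\sigma$. Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\mathbb F_p$ and real $\lambda_i\to\infty$. Let $\Lambda_0$ be its valuation ring and $\mathfrak m$ the maximal ideal. The variables $q,u$ have degree $2$, and $\theta$ has degree $1$. Put
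$$\mathcal R=\Lambda_0[q^{\pm1}],\qquad \partial_q=q\,\frac{\partial}{\partial q},\qquad \tau=u/q .$$
Products and power series of graded objects are formed degree by degree.

## 2. Differential operators in characteristic $p$

Let $\mathbb K$ be a field of characteristic $p$, and let $\mathcal L=\mathbb K[[\tau]]^m$ have standard basis $e_1,\dots,e_m$. Consider an operator
$$\Theta=-\tau\frac{d}{d\tau}+\Gamma$$
on $\mathbb K((\tau))^m$, where the matrix $\Gamma$ has at most a simple pole. Since $\Theta\tau=\tau(\Theta-1)$, the *$p$-curvature* $\Psi=\Theta^p-\Theta$ is $\mathbb K((\tau))$-linear.

The following lemma combines classical arguments of Katz [Ka] and Gérard–Levelt [GL]. What matters is that the bound does not depend on $p$.

**Lemma 2.1.** *If $\Psi$ is nilpotent, then $\Theta^l\mathcal L\subset\tau^{1-m}\mathcal L$ for all $l\ge0$.*

*Proof.* Let $0\ne e\in\mathcal L$. Since $\Theta$ satisfies a monic polynomial over $\mathbb F_p$, the pole orders of the vectors $\Theta^le$ are bounded. Let $h\le m$ be minimal such that
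$$\Theta^he=\sum_{i<h}g_i\Theta^ie,\qquad g_i\in\mathbb K((\tau)).$$

Suppose that $\lambda=\max_i\,(-\operatorname{ord}g_i)/(h-i)$ is positive. On the span of $e,\dots,\Theta^{h-1}e$ define
$$\nu\Big(\sum f_i\Theta^ie\Big)=\min_i\,(\operatorname{ord}f_i-i\lambda).$$
In this basis $\Theta$ is the sum of $-\tau\,d/d\tau$, which does not lower $\nu$, and a companion matrix, which lowers $\nu$ by at most $\lambda$. The induced map of degree $-\lambda$ on the associated graded module is the companion matrix of a polynomial other than $X^h$. It is not nilpotent, so no power of it kills the cyclic vector $e$. Hence $\nu(\Theta^le)=-l\lambda$ for all $l$, contradicting boundedness.

Thus all $g_i$ lie in $\mathbb K[[\tau]]$. The module $\sum_{i<h}\mathbb K[[\tau]]\,\Theta^ie$ is therefore $\Theta$-invariant, and it lies in $\tau^{1-m}\mathcal L$. ∎

**Proposition 2.2.** *Let $O\supset\mathbb F_p$ be a local domain with maximal ideal $\mathfrak n$ and fraction field $\mathbb K$. Let*
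$$\Theta=-\tau\frac d{d\tau}-\operatorname{diag}(a_1,\dots,a_m)+\tau^{-1}B,\qquad a_i\in\mathbb F_p,\quad B\in\operatorname{Mat}_m(\mathfrak n[[\tau]]).$$
*Let $L\in\mathbb F_p[X]$ be monic with all roots in $\mathbb F_p$. Assume that*

1. *the solutions of $L(\Theta)f=0$ span $\mathbb K((\tau))^m$ over $\mathbb K((\tau))$;*
2. *some solution $v\in\mathcal L$ has $v(0)\neq0$.*

*Then $L(-a_i-j)=0$ for some $i$ and some $0\le j<m$.*

*Proof.* The polynomial $L$ divides a power of $X^p-X$. By assumption 1 and the linearity of $\Psi$, the operator $\Psi$ is nilpotent. Put $W=\tau^m\sum_{l\ge0}\Theta^l\mathcal L$. This $\mathbb K$-subspace is $\Theta$-invariant, and Lemma 2.1 gives
$$\tau^m\mathcal L\subset W\subset\tau\mathcal L .$$
In particular $v\notin W$.

Let $\mathcal Z\subset\mathcal L$ be the space of polynomial vectors of degree less than $m$. Consider the $\mathbb K$-linear map
$$\mathcal Z\longrightarrow\mathbb K((\tau))^m/\tau^m\mathcal L,\qquad f\mapsto L(\Theta)f.$$
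In the monomial bases its matrix has entries in $O$. Modulo $\mathfrak n$ it sends $\tau^je_i$ to $L(-a_i-j)\,\tau^je_i$. If the conclusion fails, a maximal minor is a unit, so the map is injective.

But it sends $\mathcal Z\cap(W+\mathbb Kv)$, which has dimension $\dim(W/\tau^m\mathcal L)+1$, into $W/\tau^m\mathcal L$. This is a contradiction. ∎

## 3. The differential equation of the unit

To prove Theorems A and B we must establish the Conley conjecture under each of the following hypotheses. We assume one of them from now on.

**(a)** There is a compatible $J$ with no non-constant holomorphic spheres. We fix this $J$. The quantum product is then the cup product.

**(b)** $M$ is semipositive and $c_1$ is nilpotent in $QH^*(M;\mathbb Q)$. We fix a generic compatible $J$.

Let $r=\dim H^{\rm ev}(M;\mathbb Q)$. Assume that $p>r$ and that $H^*(M;\mathbb Z)$ has no $p$-torsion. Put
$$L(X)=\prod_{j=0}^{r-1}(X-j)^{n+1},\qquad \Theta_M=\partial_q\pm u^{-1}c_1*.$$
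The two signs are exchanged by $u\mapsto-u$, so the next statement does not depend on the choice.

**Proposition 3.1.** *$L(\Theta_M)1=0$ in $H^*(M;\mathcal R)[u^{\pm1}]$.*

*Proof.* In case (a), $\Theta_M^{n+1}1=0$ because $c_1^{n+1}=0$. In case (b) we use quantum Steenrod operations to control the $p$-curvature, in the spirit of Lee [Le] and Chen [Ch].

Let $\mathbb K$ be an algebraic closure of $\Lambda$, and let $\mathcal E$ be the degree zero part of $H^{\rm ev}(M;\mathbb K)[q^{\pm1}]((u))$. It has the $\mathbb K((\tau))$-basis $q^{-|b|/2}b$, where $b$ runs through a homogeneous basis of $H^{\rm ev}(M;\mathbb F_p)$. In this basis
$$\Theta_M=-\tau\frac d{d\tau}-\operatorname{diag}(|b|/2)\pm\tau^{-1}\mathsf c,$$
where $\mathsf c$ is the constant matrix of $q^{-1}c_1*$. The Gromov–Witten invariants are integers, so $\mathsf c$ is still nilpotent modulo $p$, and $\mathsf c^p=0$.

The matrix of $\Psi=\Theta_M^p-\Theta_M$ is a polynomial in $\tau^{-1}$ of degree at most $p$. Its constant term vanishes because $|b|/2\in\mathbb F_p$. Its $\tau^{-p}$ coefficient is $\pm\mathsf c^p=0$.

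*We show that $\Psi$ is nilpotent.* For $a\in QH^0(M;\mathbb F_p)$, let $\Sigma_a\in\operatorname{End}(\mathcal E)$ be the quantum Steenrod operation $Q\Sigma_a$ of [SW], taken modulo $\theta$. By [SW, §§1–2], which applies to semipositive manifolds:

- the map $a\mapsto\Sigma_a$ is a unital ring homomorphism, Frobenius-linear in the Novikov variables;
- each $\Sigma_a$ commutes with $\Theta_M$;
- modulo $\mathfrak m$, $Q\Sigma_b(1)$ is the classical Steenrod power, which equals $\pm u^{(p-1)|b|/2}b$ plus classes of higher cohomological degree.

By the third property, $1$ is a cyclic vector for the commutative $\mathbb K((\tau))$-algebra spanned by the $\Sigma_a$. Since $\Psi$ commutes with this algebra, it belongs to it.

Each $a$ is algebraic over $\Lambda$, so the eigenvalues of $\Sigma_a$ lie in $\mathbb K$. Hence $\mathcal E$ splits into joint generalized eigenspaces of the $\Sigma_a$, and these are $\Theta_M$-invariant. On each of them $\Psi$ has a single eigenvalue $\lambda\in\mathbb K((\tau))$.

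Since $[\Theta_M,\Psi]=0$, the trace of $\Psi$ on such a summand has zero derivative. The summand has dimension less than $p$, so $\lambda\in\mathbb K((\tau^p))$. The pole of $\Psi$ has order less than $p$, so $\lambda$ has no pole. Thus the non-leading coefficients of the characteristic polynomial of $\Psi$ have no pole. They are also polynomials in $\tau^{-1}$ without constant term, so they vanish. Hence $\Psi$ is nilpotent.

*We deduce the equation.* By Lemma 2.1, $L(\Theta_M)1$ has a pole of order at most $r-1$. Let $W_j$ be the $\mathbb K$-span of the vectors $\tau^{-i}u^{-|b|/2}b$ with $i\ge j$. By (1), $\Theta_M$ preserves $W_j$ and acts on $W_j/W_{j+1}$ as $j\pm c_1\cup$. Since $1\in W_0$, we get $L(\Theta_M)1\in W_r$. Every non-zero element of $W_r$ has a pole of order at least $r$, so $L(\Theta_M)1=0$. ∎

## 4. Floer complexes of the iterates

Suppose, for a contradiction, that $\varphi=\varphi_H$ has finitely many periodic points. We use the conventions of [CGG] for the action and the Conley–Zehnder index $\mu$. We write $H^k(t,\cdot)=kH(kt,\cdot)$, which generates $\varphi^k$.

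### 4.1. Normalization and grading

The Conley conjecture is known when $c_1|_{\pi_2}=0$ [GG1, He], so assume $N<\infty$. Replacing $H$ by an iterate, we arrange the following.

- For every $k$, the contractible one-periodic orbits of $H^k$ are exactly the iterates $x^k$ of the orbits $x$ in a fixed finite set $\mathcal O$ of contractible one-periodic orbits of $H$.
- No Floquet multiplier of any $x\in\mathcal O$ is a root of unity other than $1$.
- Every $x\in\mathcal O$ with rational mean index has a capping of mean index zero.

Choose a generic section of $\det_{\mathbb C}TM$. Its zero set $D$ is a codimension two submanifold dual to $c_1$, and it misses the orbits in $\mathcal O$. The section trivializes $\det_{\mathbb C}TM$ off $D$.

We compute all indices in this trivialization and grade a non-degenerate orbit by $|y|=n-\mu(y)$. The mean indices satisfy $\Delta(x^k)=k\Delta(x)$. Each $\Delta(x)$ is either irrational or an even integer.

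We use two facts about local Floer cohomology over $\mathbb F_p$.

**(F1)** *The group $HF_{\rm loc}(x^k)$ is supported in degrees $[-k\Delta(x),\,2n-k\Delta(x)]$, and its dimension is independent of $k$.* See [SaZ] and [GG2, Theorem 1.1], and [Sh2] for general coefficient fields.

**(F2)** *If $x$ has a capping of mean index zero and $HF_{\rm loc}(x^k)$ is non-zero in degree $-k\Delta(x)$ for some $k$, then $\varphi$ has infinitely many periodic points.*

The hypothesis of (F2) says that $x^k$ is a symplectically degenerate maximum. This notion is independent of the field: it means that the orbit is totally degenerate and is a strict local maximum of a generating function [Gi, GG2]. The conclusion is [GG1, Theorem 1.18] for rational $M$. For every closed $M$ it is the theorem "SDM $\Rightarrow$ Conley conjecture" of [BSWX]. Opposite sign conventions are accommodated by inverting $\varphi$.

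Put $V_k=\bigoplus_{x\in\mathcal O}HF_{\rm loc}(x^k)$ and $m=\dim V_k$. Then $m\le m_0$, where $m_0$ is the number of contractible orbits of a fixed small non-degenerate perturbation of $H$. The number $m_0$ does not depend on $p$.

### 4.2. The energy gap

Fix $k$. We use three domains: the cylinders $\mathbb R\times\mathbb R/\mathbb Z$ and $\mathbb R\times\mathbb R/p\mathbb Z$, and
$$S=\{\zeta\in\mathbb C:\ \zeta^p\neq-1\}.$$
The formula $1+\zeta^p=e^{2\pi(s+it)}$ makes $S$ a branched cover of the first cylinder. It has $p$ inputs at the punctures and one output at infinity. The generator $\sigma$ acts by $\zeta\mapsto e^{2\pi i/p}\zeta$, which is $t\mapsto t+1$ on the output end.

On each domain we consider the equation $(df-X_{\mathsf K})^{0,1}=0$, where $\mathsf K$ is a Hamiltonian-valued one-form. The unperturbed form is $H^k\,dt$, which is flat. Call $\mathsf K$ *$\varepsilon$-small* if:

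- it is within $\varepsilon$ of $H^k\,dt$ in the $C^2$-norm;
- on the cylinders, and outside a fixed compact part of $S$, it equals $K_{s,t}\,dt$, where $\partial_sK=0$ for large $|s|$ and $\iint\max_M|\partial_sK|<\varepsilon$.

We only consider solutions $f$ with contractible asymptotic orbits. For small $\varepsilon$ these orbits are close to iterates of orbits in $\mathcal O$. Extend $f$ by short cylinders to a map $\hat f$ asymptotic to the unperturbed orbits, and set
$$E(f)=\int\hat f^*\omega+\sum_{\rm inputs}\int H^k\,dt-\int_{\rm output}H^k\,dt .$$
This is additive under gluing. Its difference from the geometric energy tends to zero with $\varepsilon$, uniformly in $f$.

Choose tubular neighbourhoods $U_x\subset\mathbb R/\mathbb Z\times(M\setminus D)$ of the graphs of the $x^k$, with disjoint closures. Call $f$ *local* if $(t,f)$ takes values in a single $U_x$. A local solution misses $D$ and has $E(f)=0$.

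**Lemma 4.1.** *There is $\hbar=\hbar(k,p)>0$ such that, for sufficiently small $\varepsilon$, every non-local solution has $E(f)\ge\hbar$.*

*Proof.* Otherwise there are non-local solutions $f_j$ with $\varepsilon_j\to0$ and geometric energy tending to zero. Each graph meets $\bigcup\partial U_x$ at some point. If these points escape along an end, recentre by translation. There is too little energy for bubbling, so a subsequence converges locally to a map $f$ on one of the three domains. It satisfies $df=X_{H^k}\,dt$, and its graph meets $\bigcup\partial U_x$.

On a circle in an end, $f$ is a contractible orbit of $H^k$ of period $1$ or $p$. By uniqueness for ordinary differential equations, $f=x^k(t)$ everywhere for some $x\in\mathcal O$. This graph does not meet $\bigcup\partial U_x$, a contradiction. ∎

**Transversality.** We regularize all moduli spaces by perturbing $\mathsf K$, never $J$. Bubbles are therefore $J$-spheres, however many parameters are present. In case (a) there are none.

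In case (b), simple stable $J$-maps are regular and all $J$-spheres have $c_1\ge0$. We take $D$ and the Morse data below transverse to their evaluation maps, and the perturbed orbits disjoint from spheres with $c_1\le1$. Passing to underlying simple bubble trees then shows, as usual, that bubbling has codimension at least two [HS; MS, Ch. 6; SW, §3].

We only use moduli spaces of dimension at most one after imposing constraints. The group $G$ will act freely on the parameter spaces, so generic choices can be made equivariantly.

### 4.3. The complexes

Every solution is counted with its sign and with weight $T^{E(f)}q^{f\cdot D}$. A small generic perturbation $K$ of $H^k$ then gives a $\mathbb Z$-graded Floer cochain complex $C_k$, free over $\mathcal R$. By Lemma 4.1, its differential is the sum of the local differentials and a term divisible by $T^\hbar$. The same lemma, applied to continuation maps, shows that its homotopy type over $\mathcal R$ does not depend on $K$.

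Contract each local complex onto its cohomology and apply the homological perturbation lemma, as in [Sh2]. This gives a homotopy equivalence
$$\jmath\colon C_k^{\min}=(V_k\otimes\mathcal R,\ d_k)\longrightarrow C_k,\qquad d_k\equiv0\pmod{T^\hbar}.$$
Such a *minimal model* is unique up to isomorphism, since a homotopy equivalence between two of them is invertible modulo $\mathfrak m$. Let $\beta_k\in(0,\infty]$ be the least valuation of an entry of $d_k$. It is the length of the shortest bar of $\varphi^k$.

We use the following standard facts [PSS, Oh, Us].

**(F3)** *There is a constant $\kappa$, independent of $k$, and there are chain maps $C_k\to C_{k+1}\to C_k$ over $\mathcal R$ whose composition is homotopic to $T^\kappa$. After inverting $T$, the cohomology of $C_k$ contains a non-zero unit class $1_k$ of degree $0$, and pair-of-pants products of units are units. The spectral invariants*
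$$\rho_k=\inf\{\rho:\ T^\rho1_k\text{ is represented by a cocycle of }C_k\}$$
*are subadditive and satisfy $|\rho_k|\le k\max|H|$.*

The first assertion is Hofer continuity: in the universal cover, the distance from $\varphi^k$ to $\varphi^{k+1}$ is bounded independently of $k$. By subadditivity $\rho_k/k$ converges, so
$$p\rho_k-\rho_{pk}=o(k).\tag{2}$$

**Lemma 4.2.** $\beta_{k+1}\ge\beta_k-\kappa$.

*Proof.* We may assume $\beta_k>\kappa$. On minimal models the maps in (F3) are $m\times m$ matrices $g,g'$ with
$$g'g=T^\kappa+d_kh+hd_k=T^\kappa\cdot(\text{invertible matrix}).$$
So $T^\kappa g^{-1}$ is defined over $\mathcal R$. Now use $d_{k+1}=g\,d_k\,g^{-1}$. ∎

## 5. The connection

For a complex $(Y,d)$ with a $G$-action, put $Y_{\rm eq}=Y[[u]]\oplus\theta Y[[u]]$, with differential
$$\delta y=dy+\theta(\sigma-1)y,\qquad \delta(\theta y)=-\theta\,dy+u(1+\sigma+\dots+\sigma^{p-1})y .$$
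It computes $H^*(G;Y)$. Equivariant pairings induce cup products, which are $u$-linear on cochains and associative on cohomology [CE, Ch. XII]. Cup product with an invariant element of even degree is the naive product. In particular, a cocycle in $\operatorname{End}_{\Lambda_0}(Y)_{\rm eq}$ acts on $Y_{\rm eq}$.

The integer $k$ remains fixed throughout this section.

### 5.1. A complex with a strict action

We use the Borel construction of [Se1, ShZ], without dividing by $G$. Fix a $G$-invariant Morse–Smale pair on $S^\infty$ with one free orbit of critical points $w$ in each index $|w|\ge0$, as in [ShZ, §4]. Flow lines are directed towards increasing index. Choose the following $\varepsilon$-small data, equivariantly and compatibly with translation and breaking.

- For each $w$, a non-degenerate $p$-periodic perturbation $K_w$ of $H^k$.
- For each parametrized flow line $\gamma$ from $w$ to $w'$, a homotopy from $K_w$ to $K_{w'}$. It is constant if $\gamma$ is constant.
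- For each half flow line $\gamma\colon[0,\infty)\to S^\infty$ converging to $w$, a form $\mathsf K_\gamma$ on $S$. It equals $K\,dt$ at the inputs and $K_w\,dt$ far along the output.

The data can be kept $\varepsilon$-small over all of $S^\infty$, as follows. Put $\varepsilon_i=2^{-i-1}\varepsilon$, and take $K_w$ much closer to $H^k$ than $\varepsilon_{|w|}$. Require $\iint\max|\partial_sK|$ to be less than $\varepsilon_{|w|}-\varepsilon_{|w'|}$ for non-constant flow lines, and less than $\varepsilon-\varepsilon_{|w|}$ for half flow lines. These conditions are open, convex and preserved by concatenation. The usual induction over the compactified spaces of flow lines therefore applies, and Lemma 4.1 holds for all the data with a single $\hbar$.

Let
$$\mathbf C=\prod_w CF(K_w)[-|w|].$$
Its differential $d$ counts pairs $(\gamma,f)$ that are rigid modulo translation. The group $G$ acts strictly on $\mathbf C$, by moving $w$ and rotating loops.

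The local solutions define complexes $\bar{\mathbf C}_x$ over $\mathbb F_p$, which are bounded below and finite-dimensional in each degree. Filter them by $|w|$. Since $S^\infty$ is contractible, projection to one critical point of index zero gives
$$H(\bar{\mathbf C}_x)\cong HF_{\rm loc}(x^{kp}).\tag{3}$$

Let $CM$ be a Morse cochain complex of $M$ over $\mathbb F_p$. Put $\mathbf X=CM\otimes C_k^{\otimes p}$, where the tensor power is over $\mathcal R$ and $G$ permutes its factors cyclically. Count rigid pairs $(\gamma,f)$ on $S$, with $f(0)$ constrained by the Morse input. This gives a strictly equivariant chain map
$$P\colon\mathbf X\to\mathbf C.$$
The Morse input $1$ imposes no constraint, and $P(1\otimes\cdot)$ is the equivariant pair-of-pants product. We need the local product-isomorphism theorem of Shelukhin–Zhao [ShZ], which extends [Se1]; see also [Su, AL].

**(F4)** *The local part of $P(1\otimes\cdot)$ induces a map*
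$$H^j\big(G;CF_{\rm loc}(x^k)^{\otimes p}\big)\to H^j(G;\bar{\mathbf C}_x)$$
*which is an isomorphism for all large $j$.*

The action on $\bar{\mathbf C}_x$ is free, so the target is computed by the invariant subcomplex, which is the local Borel complex of [ShZ]. Thus (F4) is their isomorphism on local Tate cohomology. By continuation it does not depend on the perturbation data.

### 5.2. Construction of the connection

Give $\mathbb R/p\mathbb Z$ the cell structure formed by the $G$-translates of $o=\{0\}$ and $I=[0,1]$. Grade cellular chains negatively.

For a cell $c$, let $\iota(c)\in\operatorname{End}(\mathbf C)$ count triples $(\gamma,f,z)$, rigid modulo translation, with
$$z\in\mathbb R\times c,\qquad f(z)\in D.$$
This operator has degree $2-\dim c$. The ends of the one-dimensional moduli spaces come from breaking and from $z$ reaching $\mathbb R\times\partial c$. So $\iota$ is an equivariant chain map: $[d,\iota(c)]=\iota(\partial c)$.

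For the fundamental cycle $[S^1]=\sum\sigma^jI$, we are counting the solutions that define $d$, each with the extra factor $f\cdot D$. We fix the overall sign of $\iota$ so that
$$\iota([S^1])=[d,\partial_q].$$
Here $\partial_q$ differentiates coefficients in the basis of orbits, and it commutes with $G$.

Since $\partial I=\sigma o-o$, we have $\delta(o+\theta I)=u[S^1]$. Therefore
$$\nabla=u\,\partial_q-\iota(o)-\theta\,\iota(I)$$
is a cocycle in $\operatorname{End}_{\Lambda_0}(\mathbf C)_{\rm eq}$. It acts on $\mathbf C_{\rm eq}$ as a chain map of degree $2$. Local solutions miss $D$, so
$$\nabla-u\partial_q\ \text{ is }\mathcal R[[u]]\text{-linear and divisible by }T^\hbar.\tag{4}$$

There is a similar cocycle for $\mathbf X$. Represent $c_1*$ on $CM\otimes\mathcal R$ by counting slightly perturbed three-pointed spheres with one point on $D$. Let $b_j$ be $[d,\partial_q]$ acting on the $j$-th factor $C_k$. Since $\sum b_j=[d,\partial_q]$ on $\mathbf X$, the element
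$$\nabla_{\mathbf X}=u\,\partial_q\pm(c_1*)\otimes\mathrm{id}-\theta\, b_1$$
is a cocycle for either sign.

**Proposition 5.1.** *For one choice of this sign, $T(\nabla P-P\nabla_{\mathbf X})$ is a coboundary in $\operatorname{Hom}_{\Lambda_0}(\mathbf X,\mathbf C)_{\rm eq}$.*

*Proof.* We adapt the moving point argument of [SW] to a surface with ends.

*Step 1: a relation among cells.* Compactify $S$ by adding the output circle and the input circles $Z_1,\dots,Z_p$, all oriented by $t$. Let $z_0$ be the origin, and let $\ell$ be the positive real ray from $z_0$ to $o$. Let $\Omega$ be the sector between $\ell$ and $\sigma\ell$. It contains exactly one input circle, which we call $Z_1$. Then
$$\partial\ell=o-z_0,\qquad\partial\Omega=\ell+I-\sigma\ell-Z_1,\qquad\sum_j\sigma^j\Omega=[S].$$
Let $Y$ be the complex spanned by the translates of $z_0,o,I,Z_1,\ell,\Omega$. In $Y_{\rm eq}$ we have
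$$\delta(\ell-\theta\,\Omega)=(o+\theta I)-(z_0+\theta Z_1)-u[S].\tag{5}$$

*Step 2: a chain map $\Pi\colon Y\to T^{-1}\operatorname{Hom}(\mathbf X,\mathbf C)$.* On cells of the output circle put $\Pi(c)=\iota(c)P$. Put
$$\Pi(Z_j)=Pb_j,\qquad \Pi(z_0)=\mp P\circ((c_1*)\otimes\mathrm{id}).$$
For a translate $c$ of $\ell$ or $\Omega$, count rigid triples $(\gamma,f,z)$, where $(\gamma,f)$ is as in the definition of $P$, $z\in c$ and $f(z)\in D$.

This count needs a modification near $z=0$. There the marked surface $(S,0,z)$ degenerates to $S$ with a three-pointed sphere attached. The sphere has coordinate $\zeta/z$, so $G$ acts trivially on it. For $z$ in a small disc about $0$, let the perturbation depend on $z$, equivariantly in $(\gamma,z)$. At $z=0$ it should equal $\mathsf K_\gamma$ on $S$ and the perturbation defining $c_1*$ on the sphere. We keep the additional curvature so small that all solutions have $E>-1$.

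The end $z=0$ of $\ell$ now contributes a count of nodal curves. Insert a gradient segment of length in $[0,\infty]$ at the node. This gives a $G$-invariant homotopy between that count and $\Pi(z_0)$, and it determines the sign in $\Pi(z_0)$. Add this homotopy to the count for every $\sigma^j\ell$. This does not change $\Pi(\ell-\sigma\ell)$.

The remaining ends of the one-dimensional moduli spaces are of three kinds.

- A trajectory breaks off while $z$ stays on $S$. These ends give $[d,\Pi(c)]$.
- The point $z$ reaches a ray bounding its sector. These give the terms $\Pi(\sigma^j\ell)$.
- The point $z$ escapes along an end of $S$. The asymptotic orbits miss $D$, so $z$ lands on a non-trivial trajectory. These give the terms $\iota(\cdot)P$ and $Pb_j$.

Thus $[d,\Pi(c)]=\Pi(\partial c)$, and $\Pi$ is an equivariant chain map.

*Step 3: the divisor relation.* In $\Pi([S])$ the point $z$ is unconstrained. Deform the perturbation, equivariantly and only for $z$ in the small disc, to the $z$-independent one. The locus $z=0$ has codimension two, so the parametrized moduli spaces of dimension at most one avoid it. For the $z$-independent perturbation we count the solutions that define $P$, each with the factor $f\cdot D$. Hence
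$$\Pi([S])=\partial_qP-P\partial_q+[d,Q]$$
for a $G$-invariant $Q\in T^{-1}\operatorname{Hom}(\mathbf X,\mathbf C)$. The sign agrees with our normalization of $\iota$. Indeed, $f\cdot D$ is additive under breaking, so the boundary relation for $[S]$ is the $\partial_q$-derivative of $dP=Pd$.

*Step 4.* Apply $\Pi$ to (5). We obtain
$$\nabla P-P\nabla_{\mathbf X}=-\delta\big(\Pi(\ell)-\theta\,\Pi(\Omega)+uQ\big).$$
After multiplication by $T$, the primitive is defined over $\Lambda_0$. ∎

Write $\hat L(\nabla)=u^{\deg L}L(u^{-1}\nabla)$. This is a polynomial in $u$ and $\nabla$.

**Corollary 5.2.** *Let $y\in C_k$ be homogeneous with $dy\equiv0\pmod{T^R}$. Then, for $e=0,1$,*
$$T\,\hat L(\nabla)\,\big[P(\theta^e\,1\otimes y^{\otimes p})\big]=0\quad\text{in }H^*(G;\mathbf C/T^R).$$

*Proof.* Work modulo $T^R$. Since $p$ is odd, $y^{\otimes p}$ is an invariant cocycle. Put $\eta=\partial_qy\otimes y^{\otimes(p-1)}$. Then
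$$\partial_q(y^{\otimes p})=\sum_j\sigma^j\eta,\qquad b_1(y^{\otimes p})=d\eta .$$
So for every even cocycle $a\in CM\otimes\mathcal R[u]$,
$$\nabla_{\mathbf X}(a\otimes y^{\otimes p})=(u\,\Theta_Ma)\otimes y^{\otimes p}+\delta(\theta\,a\otimes\eta).$$
Proposition 3.1 now gives $\hat L(\nabla_{\mathbf X})[1\otimes y^{\otimes p}]=0$. By Proposition 5.1, $TP$ intertwines $\nabla_{\mathbf X}$ and $\nabla$ on cohomology. This proves the case $e=0$. The case $e=1$ follows by taking the cup product with $\theta\in H^1(G;\mathbb F_p)$. ∎

## 6. The equivariant minimal model

Contract each $\bar{\mathbf C}_x$ onto its cohomology (3). The rest of the differential of $\mathbf C_{\rm eq}$ is a sum of terms that are divisible by $T^\hbar$ or raise the degree in $u,\theta$. So the series in the perturbation lemma converge. We obtain a complex $(\mathcal V_k,d_{\mathcal V})$ and $\mathcal R[[u]]$-linear homotopy equivalences
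$$i\colon\mathcal V_k\to\mathbf C_{\rm eq},\qquad\pi\colon\mathbf C_{\rm eq}\to\mathcal V_k,\qquad\pi i=\mathrm{id}.$$

The module $\mathcal V_k$ is free over $\mathcal R[[u]]$ on elements $x_1,\dots,x_m,\theta x_1,\dots,\theta x_m$. Here the $x_i$ form a homogeneous basis of $V_{kp}$, each belonging to a single orbit. By (3), setting $u=\theta=0$ gives a minimal model of $C_{kp}$.

Modulo $T^\hbar$, the maps $i$ and $\pi$ do not involve $q$. Hence the operator $\pi\nabla i$, which we again denote by $\nabla$, satisfies (4).

Define the chain map
$$\mathcal P=\pi\circ P\circ(1\otimes\jmath^{\otimes p})\colon\big((C_k^{\min})^{\otimes p}\big)_{\rm eq}\to\mathcal V_k.$$
Let $y_1,\dots,y_m$ be a homogeneous basis of $V_k$, each element belonging to a single orbit.

**Lemma 6.1.** *Modulo $\mathfrak m$, the $2m$ vectors $\mathcal P(\theta^ey_i^{\otimes p})$, $e=0,1$, are linearly independent over $\mathbb F_p[u]$. Their coordinates are polynomials in $u$ of degree at most $np$.*

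*Proof.* Only local solutions contribute modulo $\mathfrak m$. The non-diagonal basis tensors span a free $G$-submodule of $HF_{\rm loc}(x^k)^{\otimes p}$. So in high degrees the classes $u^j\theta^ey_i^{\otimes p}$ belonging to $x$ form a basis of the source in (F4). Independence follows from (F4).

If $y_i$ belongs to $x$, then by (F1) the degree of $\theta^ey_i^{\otimes p}$ is at most $2np+1-kp\Delta(x)$. The generators belonging to $x^{kp}$ have degree at least $-kp\Delta(x)$. This gives the degree bound. ∎

The next lemma is a form of the Smith inequality for bar lengths [Sh2, ÇGG3].

**Lemma 6.2.** *If $0<R\le\beta_k$ and $R$ is finite, then $d_{\mathcal V}\equiv0\pmod{T^{pR}}$. In particular $\beta_{kp}\ge p\beta_k$.*

*Proof.* Fix $y=y_i$ and $e\in\{0,1\}$. Let $Y$ be the two-dimensional acyclic complex over $\mathbb F_p$ with basis $a,da$, where $|a|=|y|$. Write $Y^{\otimes p}=Y_0\oplus\dots\oplus Y_p$ according to the number of factors $da$. For $0<j<p$ the $G$-module $Y_j$ is free, so it has no group cohomology in positive degrees.

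Starting from $\xi_0=u^p\theta^ea^{\otimes p}$, we can therefore choose $\xi_j\in(Y_j)_{\rm eq}$ successively so that
$$\delta(\xi_0+\dots+\xi_{p-1})\in(Y_p)_{\rm eq}.$$
The chain map $a\mapsto y$ sends $Y_j$ to multiples of $T^{jR}$. The image $\xi$ of $\sum\xi_j$ thus satisfies
$$\xi\equiv u^p\theta^ey^{\otimes p}\pmod{\mathfrak m},\qquad\delta\xi\equiv0\pmod{T^{pR}}.$$

So $d_{\mathcal V}$ kills the $2m$ vectors $\mathcal P(\xi)$ modulo $T^{pR}$. Each graded piece of $\mathcal V_k$ is free of rank $m$ over $\Lambda_0[[\tau]]$. After multiplication by powers of $q$, it contains $m$ of these vectors. By Lemma 6.1 their determinant $h$ is non-zero modulo $\mathfrak m$. By Cramer's rule, $hg\equiv0\pmod{T^{pR}}$ for every entry $g$ of $d_{\mathcal V}$ on this piece.

Write $h=\tau^jh_1+T^\lambda h_2$ with $h_1$ a unit and $\lambda>0$. If $T^s$ divides $g$, the congruence shows that $T^{\min(s+\lambda,\,pR)}$ divides $g$. By iteration, $T^{pR}$ divides $g$.

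The last assertion follows by setting $u=\theta=0$. ∎

## 7. Proof of Theorems A and B

### Step 1. Choice of $p$ and of the iterates

Put $b_0=n+m_0+r$. Fix an odd prime $p>b_0\,|\mathcal O|$ such that $H^*(M;\mathbb Z)$ has no $p$-torsion.

Call $k$ *good* if, for every $x\in\mathcal O$ with irrational $\Delta(x)$, the fractional part of $k\Delta(x)/2$ lies outside $[0,b_0/p]$. Orbits of an irrational rotation equidistribute uniformly in the starting point, and $|\mathcal O|\,b_0/p<1$. So there is $k_0$ such that any $k_0$ consecutive integers include a good one.

Lemma 6.2 gives $\beta_{p^j}\ge p^j\beta_1$. Lemma 4.2 then gives
$$\beta_k\ge p^j\beta_1-k_0\kappa\qquad\text{for }p^j\le k\le p^j+k_0 .$$
Hence there are a constant $\eta>0$ and an infinite set $\mathcal K$ of good integers such that
$$\beta_k\ge\eta k\qquad\text{for all }k\in\mathcal K.$$

### Step 2. Approximate solutions

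Let $k\in\mathcal K$ and put $a_i=\lceil|x_i|/2\rceil$. Let $e_i$ be $q^{-a_i}x_i$ or $q^{-a_i}\theta x_i$, whichever has degree zero. The $e_i$ form a basis of $\mathcal V_k^0$ over $\Lambda_0[[\tau]]$.

We have $\partial_q(\tau^je_i)=-(j+a_i)\tau^je_i$. So by (4) the operator $\Theta_k=u^{-1}\nabla$ on $\mathcal V^0_k[\tau^{-1}]$ has the form
$$\Theta_k=-\tau\frac d{d\tau}-\operatorname{diag}(a_i)+\tau^{-1}B_k,\qquad B_k\in\operatorname{Mat}_m(\mathfrak m[[\tau]]).$$
After shrinking $\mathcal K$, we may assume that the residues of the $a_i$ modulo $p$ do not depend on $k$.

By Lemma 6.2, the complex $\mathcal V_k/T^{\eta k}$ has zero differential. It therefore equals $H^*(G;\mathbf C/T^{\eta k})$, and Corollary 5.2 becomes a congruence between vectors. We apply it twice.

*A full set of solutions.* Each $y_i$ is a cocycle modulo $T^{\eta k}$. Take whichever of $\mathcal P(y_i^{\otimes p})$ and $\mathcal P(\theta y_i^{\otimes p})$ has even degree. Move it to degree zero by a factor $u^jq^{pl}$ with $0\le j<p$ and $l\in\mathbb Z$. Such factors commute with $\nabla$. The resulting $m$ vectors are the columns of a matrix $F_k$ over $\Lambda_0[[\tau]]$ with
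$$L(\Theta_k)F_k\equiv0\pmod{T^{\eta k-1}}.\tag{6}$$
By Lemma 6.1, some coefficient of $\det F_k$ in $\tau$-degree at most $m(n+1)p$ is a unit of $\Lambda_0$.

*The solution given by the unit.* Let $y\in C_k^{\min}$ be a degree zero cocycle representing $T^{\rho_k+1}1_k$. Put $v_k=\mathcal P(y^{\otimes p})\in\mathcal V_k^0$. Then
$$L(\Theta_k)v_k\equiv0\pmod{T^{\eta k-1}}.\tag{7}$$
Setting $u=\theta=0$ turns $\mathcal P$ into the ordinary $p$-fold product. It turns $v_k$ into a cocycle representing $T^{p(\rho_k+1)}1_{kp}$.

If $T^s$ divides $v_k|_{\tau=0}$, then it divides this cocycle, and so $p(\rho_k+1)-s\ge\rho_{kp}$. By (2),
$$\text{some coordinate of }v_k|_{\tau=0}\text{ has valuation at most }p\rho_k-\rho_{kp}+p=o(k).\tag{8}$$

### Step 3. Passage to the limit

Fix a non-principal ultrafilter $\mathcal U$ on $\mathcal K$. Put
$$O=\Big(\prod_{k\in\mathcal K}\Lambda_0\Big)\Big/\mathfrak p,\qquad \mathfrak p=\Big\{(g_k):\ \lim_{\mathcal U}\frac{\operatorname{val}g_k}{k}>0\Big\},$$
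where the limit is taken in $[0,\infty]$.

The ideal $\mathfrak p$ is prime because valuations add. Of any two elements of $O$, one divides the other. So $O$ is a valuation ring, and in particular a local domain. Sequences in $\mathfrak m$ give non-units of $O$. Sequences of valuation $o(k)$ give non-zero elements.

Coefficient by coefficient, the sequences $B_k,F_k,v_k$ define $B,F,v$ over $O[[\tau]]$. The matrix $B$ defines an operator $\Theta$ of the form required in Proposition 2.2.

Each $\tau$-coefficient in (6) and (7) involves only finitely many coefficients of $B_k,F_k,v_k$, through a formula independent of $k$. Hence
$$L(\Theta)F=0,\qquad L(\Theta)v=0$$
hold exactly. The unit coefficient of $\det F_k$ occurs in bounded degree, so $\det F\ne0$. By (8), $v(0)\ne0$.

Proposition 2.2 now applies. The roots of $L$ are $0,\dots,r-1$, so there are an index $i$ and an integer $h$ with
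$$a_i+h\equiv0\pmod p,\qquad0\le h\le m+r-2.\tag{9}$$

### Step 4. A symplectically degenerate maximum

Fix any $k\in\mathcal K$. Let $x\in\mathcal O$ be the orbit with $x_i\in HF_{\rm loc}(x^{kp})$, and put $\alpha=k\Delta(x)/2$. By (F1), $0\le|x_i|+2p\alpha\le2n$. Therefore
$$0\le a_i+p\alpha\le n+\tfrac12 .$$
By (9), $a_i+h=-pl$ for some integer $l$. Thus
$$p(\alpha-l)=(a_i+p\alpha)+h\in[0,b_0].\tag{10}$$

Since $k$ is good, (10) shows that $\Delta(x)$ is rational. By the normalization in §4.1, $x$ has a capping of mean index zero and $\alpha$ is an integer. Since $b_0<p$, (10) forces $\alpha=l$. Both summands in (10) are non-negative, so $a_i=-p\alpha$. Hence
$$-kp\,\Delta(x)\le|x_i|\le2a_i=-kp\,\Delta(x).$$

So $HF_{\rm loc}(x^{kp})$ is non-zero in degree $-kp\,\Delta(x)$. By (F2), $\varphi$ has infinitely many periodic points, contrary to our assumption.

The Conley conjecture therefore holds under each of the hypotheses (a) and (b). This proves Theorems A and B. ∎
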